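\documentclass{amsart}
\usepackage{amssymb,amsmath}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Problem}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On topological Tverberg numbers of complexes and simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 52A35, Secondary 55M20, 55M30, 57Q35}

\begin{abstract}
Let $N_r(d)$ be the least $N$ such that every continuous map of the $N$-simplex to $\R^d$ identifies $r$ points from pairwise disjoint faces. We prove the inequality $N_r(d)\ge r(d-3\sqrt d)$ when $r$ is not a prime power, and the inequality $N_r(d)\le r(d+1)-2$ when $2r+1$ is prime. The second one disproves the formula for $N_r(d)$ conjectured by Blagojevi\'c, Frick, and Ziegler. We obtain $N_r(d)\sim rd$ for infinitely many $r$, including all $r\le 33$ that are not prime powers.

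For every $r$ we also find, up to an additive constant, the least dimension of a Euclidean space in which all $k$-complexes admit almost $r$-embeddings.
\end{abstract}

\maketitle

\section{Introduction}

Points $x_1,\dots,x_r$ of a simplicial complex $K$ are called {\em disjoint} if they lie in pairwise disjoint faces. A continuous map $f:K\to\R^d$ is an {\em almost $r$-embedding} if no $r$ disjoint points have the same image. The {\em topological Tverberg number} $N_r(d)$ is the least $N$ for which the $N$-simplex $\Delta_N$ has no almost $r$-embedding in $\R^d$.

Generic affine maps show that $N_r(d)\ge (r-1)(d+1)$, and Tverberg proved that affine maps can do no better~\cite{Tv}. The equality $N_r(d)=(r-1)(d+1)$ was established for prime $r$ by B\'ar\'any, Shlosman, and Sz\H ucs~\cite{BSS} and for prime powers by \"Ozaydin~\cite{Oz} and Volovikov~\cite{Vo1}. For all other $r$ it fails in high dimensions~\cite{Fr,BFZ2}. The counterexamples combine a theorem of \"Ozaydin, the $r$-fold Whitney trick of Mabillard and Wagner~\cite{MW1}, and a reduction to skeleta found by Gromov~\cite{Gr} and by Blagojevi\'c, Frick, and Ziegler~\cite{BFZ1}.

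This left open the problem of finding $N_r(d)$ when $r$ is not a prime power. For such $r$ and $d>r$, Blagojevi\'c, Frick, and Ziegler conjectured~\cite[Conjecture 5.5]{BFZ2} that
\begin{equation}\label{conj}
N_r(d)=r(d+1)-1.
\end{equation}
The best lower bound for large $d$ known to us is due to Avvakumov, Karasev, and Skopenkov~\cite{AKS}:
\begin{equation}\label{old}
N_r(d)\ge r(d+1)-r\left\lceil\frac{d+2}{r+1}\right\rceil-1 .
\end{equation}
On the other hand, $N_r(d)\le (q-1)(d+1)$ for every prime power $q\ge r$. Thus in the first case, $r=6$, these bounds place the growth rate of $N_r(d)$ between $36/7$ and $6$. The bound~(\ref{old}) exhausts the metastable range, in which the $r$-fold Whitney trick is available~\cite{MW2}.

\

Our constructions use no Whitney trick. They are related to an idea from Dranishnikov's paper~\cite[Section 5.1]{Dr} on the distributional category, an invariant introduced in~\cite{DJ,KW}. He showed that a finite regular covering carries a function that is nonconstant on every fiber exactly when it has a continuous section by probability measures, none of which has full support. In~\cite{Dr} this turns Borsuk--Ulam theorems into lower bounds for lens spaces.

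We construct similar functions on the coverings formed by the multiple points of a map. Informally, let $g:K\to\R^D$ have at most $j$ points in a fiber. The fibers with exactly $j$ points form a $j$-sheeted covering whose total space lies in $K$. So a continuous family of nonuniform distributions on these fibers is a function on a part of $K$, and adding this function to $g$ as a new coordinate destroys all $j$-fold points. Then one can repeat the procedure for $j-1$. For double points, lifts of this kind are well known; see~\cite{Me}.

Let $e_r(k)$ be the least $d$ such that every finite $k$-dimensional complex has an almost $r$-embedding in $\R^d$. In the first part of the paper we prove the following.

\

{\bf Theorem A.} (Theorem~\ref{complexes}) {\em Let $r\ge2$, $k\ge 1$, and let $q$ be the least prime power with $q\ge r$. Then}
$$
\left\lfloor\frac{qk}{q-1}\right\rfloor+1\ \le\ e_r(k)\ \le\ \left\lfloor\frac{qk}{q-1}\right\rfloor+1+2(q-r).
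$$

The first inequality is the generalized van Kampen--Flores theorem~\cite{Sa,Vo2}. The second improves the bound $e_r(k)\le k+\lceil (k+3)/r\rceil$ of~\cite{AKS} for large $k$ whenever neither $r$ nor $r+1$ is a prime power.

For simplices our procedure has to pass through multiplicities $j$ that are prime powers. There a count of vertices provides the required distributions explicitly.

\

{\bf Theorem B.} (Theorem~\ref{lower}) {\em If $r$ is not a prime power, then for all $d$,}
$$N_r(d)\ge r\,(d-3\sqrt d\,).$$

Thus the leading term of~(\ref{conj}) is a valid lower bound for every such $r$. It turns out that the formula itself is false.

\

{\bf Theorem C.} (Theorem~\ref{upper}) {\em If $r\ge 2$ and $2r+1$ is prime, then for all $d$,}
$$N_r(d)\le r(d+1)-2.$$

The idea of replacing $r$ disjoint faces by a prime number of cyclically arranged, overlapping faces is taken from the preprint of Frick and Sober\'on~\cite{FS}. That preprint announces the inequality $N_r(d)\le r(d+1)-1$ for all $r$. We do not use this statement.

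At the end of the paper we compare the two bounds. They give
$$\lim_{d\to\infty}N_r(d)/d=r$$
for every $r$ that is not a prime power and for which $r+1$ is a prime power or $2r+1$ is a prime. For example,
$$6d-18\sqrt d\ \le\ N_6(d)\ \le\ 6d+4 .$$
We do not determine the exact value of $N_r(d)$, and for the remaining $r$, the first of which is $34$, we do not determine the limit.

\section{Preliminaries}

\subsection{Notations and conventions}
All maps are continuous and all complexes are finite. We view a point $x$ of a complex $K$ as a probability measure on the vertices, with weights $x(v)$ and support $\supp x$. Points are disjoint exactly when their supports are pairwise disjoint. This is a closed condition. We use the Euclidean metric on $K$. A tuple of points is {\em $\delta$-separated} if all distances between its entries are at least $\delta$. We say that a map is {\em constant on a tuple} if it takes the same value at all its entries.

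An almost $r$-embedding is an almost $r'$-embedding for every $r'\ge r$. Hence $N_r(d)\le N_{r'}(d)$.

\subsection{Tverberg numbers and skeleta}

\begin{thm}[\cite{BSS,Oz,Vo1}]\label{primepower}
If $q$ is a prime power, then $N_q(d)=(q-1)(d+1)$.
\end{thm}

\begin{prop}[\cite{Gr,BFZ1}]\label{constraint}
Let $K$ be the $k$-skeleton of $\Delta_N$, where $N=r(k+2)-2$. If $K$ has an almost $r$-embedding in $\R^d$, then $N_r(d+1)\ge r(k+2)-1$.
\end{prop}
\begin{proof}
Extend the almost $r$-embedding to $\Delta_N$ and add the coordinate $\dist(x,K)$. Since $\Delta_N$ has fewer than $r(k+2)$ vertices, one of any $r$ disjoint points lies in $K$. If these points have the same image, then all of them lie in $K$, which is impossible.
\end{proof}

\subsection{Splittings}
Let $K$ be a complex and let $X\subset K^j$ be a set of tuples of distinct points, invariant under the symmetric group $S_j$. For $x\in X$ and $\pi\in S_j$ we write $x^\pi=(x_{\pi(1)},\dots,x_{\pi(j)})$.

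\begin{defin}
A {\em splitting} of $X$ is a map $u=(u_1,\dots,u_j):X\to(\R^2)^j$ such that $u_i(x^\pi)=u_{\pi(i)}(x)$ for all $x,\pi,i$, and for no $x\in X$ are the values $u_1(x),\dots,u_j(x)$ all equal.
\end{defin}

A section of the $j$-sheeted covering $X/S_{j-1}\to X/S_j$ by nonuniform probability measures is a splitting with values in $\R\subset\R^2$. Conversely, if the $u_i$ are real valued, then subtracting $\min_i u_i$ and normalizing gives a section by measures with at most $j-1$ atoms. This is the correspondence from~\cite{Dr}. The second coordinate is allowed for the sake of the following extension of \"Ozaydin's theorem, due to Avvakumov, Karasev, and Skopenkov. We recall its proof.

\begin{thm}[\cite{AKS}]\label{Ozaydin}
If $j\ge2$ is not a prime power, then every compact $X$ as above admits a splitting.
\end{thm}
\begin{proof}
Let $S$ be the unit sphere in $\{z\in\mathbb C^j\mid\sum z_i=0\}$. The group $S_j$ preserves its orientation. We need an equivariant map $X\to S$.

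For $0<a<j$ the points of $S$ with isotropy group $H=S_a\times S_{j-a}$ form a circle. Let $z$ be such a point, and let $B'\subset B$ be small concentric balls around it. Modify the identity map of $S$ on $B$ as follows. Stretch the shell $B\setminus B'$ radially over $B$, so that $\partial B'$ goes to $z$, and map $B'/\partial B'$ onto $S$ by an $H$-equivariant homeomorphism that sends $\partial B'$ to $z$. Its degree can have either sign, since the reflection in the direction of the circle commutes with $H$. Repeating this equivariantly along the orbit of $z$ changes the degree by $\pm\binom ja$. Since $j$ is not a prime power, the numbers $\binom ja$ have greatest common divisor $1$. Using several disjoint orbits, we obtain an equivariant map $\varphi:S\to S$ of degree $0$. It is null-homotopic.

A partition of unity gives an equivariant map from $X$ to a finite join $E$ of copies of $S_j$, which is a free $S_j$-complex. If $\psi$ is an equivariant map from the $(m-1)$-skeleton of $E$ to $S$, then $\varphi\psi$ is null-homotopic on the boundary of every $m$-cell, so it extends equivariantly to the $m$-skeleton. By induction we get an equivariant map $E\to S$.
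\end{proof}

\subsection{General position}
The next statement is a form of a classical theorem of Hurewicz~\cite{Hu}.

\begin{prop}\label{generic}
For every complex $K$ and every $D\ge1$ there is a map $g:K\to\R^D$ such that any distinct points $x_1,\dots,x_j$ with the same image satisfy
\begin{equation}\label{count}
\sum_{i=1}^j\bigl(|\supp x_i|-1\bigr)\ge (j-1)D .
\end{equation}
\end{prop}
\begin{proof}
Fix $\delta>0$ and faces $\sigma_1,\dots,\sigma_j$, not necessarily different, such that $\sum\dim\sigma_i<(j-1)D$. Let $U$ be the set of maps $K\to\R^D$ that are nonconstant on each $\delta$-separated tuple in $\prod\sigma_i$. By compactness $U$ is open in the uniform topology. By the Baire theorem it suffices to show that $U$ is dense.

Approximate a given map by one that is affine on the simplices of a subdivision of mesh less than $\delta/2$. The entries of a $\delta$-separated tuple in $\prod\sigma_i$ are interior points of pairwise disjoint simplices $\tau_i\subset\sigma_i$ of the subdivision. Put $m=\sum\dim\tau_i<(j-1)D$. The placements in $\R^D$ of the vertices of $\tau_1,\dots,\tau_j$ form a space of dimension $(m+j)D$. A placement for which the images of the open simplices meet is determined by the common point, its barycentric coordinates, and all vertices but one of each $\tau_i$. These are $D+m+mD<(m+j)D$ parameters, so such placements have measure zero. Hence a small perturbation of the images of the vertices gives a map in $U$.
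\end{proof}

\section{Almost $r$-embeddings of complexes}

\subsection{Removing multiple points}
Points of a fiber can merge as the fiber varies, so the multiple points of a map need not form a covering. For this reason we require that a point determine its fiber only approximately.

\begin{prop}\label{lift}
Let $X\subset K^j$ be a compact invariant set of tuples of distinct points that admits a splitting. Then there is $\eta>0$ with the following property. Suppose that $f:K\to\R^m$ satisfies the condition
\begin{itemize}
\item[$(*)$] if $f$ is constant on $x\in X$, then every point of $f^{-1}(f(x_1))$ is at distance less than $\eta$ from one of $x_1,\dots,x_j$.
\end{itemize}
Then there is $h:K\to\R^2$ such that $(f,h)$ is nonconstant on every $x\in X$.
\end{prop}
\begin{proof}
Let $u$ be a splitting. By compactness there is $\varepsilon>0$ such that for each $x\in X$ some two of the values $u_i(x)$ are at least $2\varepsilon$ apart. Choose $\eta>0$ so that all tuples in $X$ are $2\eta$-separated, and $|u_1(x)-u_1(x')|<\varepsilon$ whenever $x,x'\in X$ and $\dist(x_i,x_i')<\eta$ for all $i$.

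Let $f$ satisfy $(*)$, and let $Z\subset X$ be the compact invariant set of tuples on which $f$ is constant.

Claim: {\em If $x,x'\in Z$ and $x_1=x_1'$, then $|u_1(x)-u_1(x')|<\varepsilon$.}

Indeed, by $(*)$ each $x_i'$ is at distance less than $\eta$ from some $x_{\pi(i)}$. Since both tuples are $2\eta$-separated, $\pi$ is a permutation and $\pi(1)=1$. Then $|u_1(x^\pi)-u_1(x')|<\varepsilon$ and $u_1(x^\pi)=u_1(x)$.

By the Claim, for each $a\in K$ there is $c_a\in\R^2$ such that $|c_a-u_1(x)|<\varepsilon$ for all $x\in Z$ with $x_1=a$. The set
$$O_a=K\setminus\{x_1\mid x\in Z,\ |c_a-u_1(x)|\ge\varepsilon\}$$
is an open neighborhood of $a$. Take a finite partition of unity $\{\rho_a\}$ subordinate to the cover $\{O_a\}$ and put $h=\sum\rho_ac_a$. By convexity, $|h(x_1)-u_1(x)|<\varepsilon$ for all $x\in Z$. By symmetry, $|h(x_i)-u_i(x)|<\varepsilon$ for all $x\in Z$ and all $i$. Hence $h$ is nonconstant on every $x\in Z$, and $f$ is nonconstant on the other tuples of $X$.
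\end{proof}

Fix $r\ge 2$ and a map $g:K\to\R^D$. For $j\ge r$ we denote by $T_j$ the set of all tuples of $j$ distinct points in one fiber of $g$ among which some $r$ points are disjoint. The set $T_j(\delta)$ of $\delta$-separated tuples in $T_j$ is compact and invariant.

\begin{thm}\label{descent}
Suppose that every fiber of $g:K\to\R^D$ has at most $s$ points, where $s\ge r-1$, and that $T_j(\delta)$ admits a splitting for all $r\le j\le s$ and all $\delta>0$. Then $K$ has an almost $r$-embedding in $\R^{D+2(s-r+1)}$.
\end{thm}
\begin{proof}
First we choose scales $\delta_r\ge\delta_{r+1}\ge\dots\ge\delta_{s+1}>0$. Let $\delta_r$ be a positive lower bound for the distances between disjoint faces of $K$, so that $T_r(\delta_r)=T_r$. Given $\delta_j$ with $j\le s$, let $\eta_j$ be the number provided by Proposition~\ref{lift} for $X=T_j(\delta_j)$, and put $\delta_{j+1}=\min\{\delta_j,\eta_j\}$.

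Now by descending induction on $j$ we construct maps
$$f_j=(g,h_s,\dots,h_j):K\to\R^{D+2(s-j+1)}$$
that are nonconstant on each tuple in $T_j(\delta_j)$. Since $T_{s+1}$ is empty, we can take $f_{s+1}=g$.

Assume that $f_{j+1}$ is constructed and that it is constant on $x\in T_j(\delta_j)$. Let $z$ be a point with $f_{j+1}(z)=f_{j+1}(x_1)$. If $\dist(z,x_i)\ge\delta_{j+1}$ for all $i$, then $(x_1,\dots,x_j,z)$ belongs to $T_{j+1}(\delta_{j+1})$ and $f_{j+1}$ is constant on it, a contradiction. Thus $f_{j+1}$ satisfies $(*)$ with $\eta=\eta_j$, and Proposition~\ref{lift} gives $h_j$.

If $f_r$ were constant on a tuple of $r$ disjoint points, then so would be $g$, and this tuple would belong to $T_r=T_r(\delta_r)$. Hence $f_r$ is an almost $r$-embedding.
\end{proof}

\subsection{The almost embedding dimension}

\begin{thm}\label{complexes}
Let $r\ge2$, $k\ge1$, and let $q$ be the least prime power with $q\ge r$. Put $D=\lfloor qk/(q-1)\rfloor+1$. Then
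$$D\le e_r(k)\le D+2(q-r).$$
\end{thm}
\begin{proof}
Let $\dim K=k$ and let $g:K\to\R^D$ be given by Proposition~\ref{generic}. Since $qk<(q-1)D$, every fiber of $g$ has at most $q-1$ points. No $j$ with $r\le j\le q-1$ is a prime power. By Theorems~\ref{Ozaydin} and~\ref{descent} with $s=q-1$, the complex $K$ has an almost $r$-embedding in $\R^{D+2(q-r)}$.

Conversely, let $d=e_r(k)$. Then the $k$-skeleton of $\Delta_{q(k+2)-2}$ has an almost $q$-embedding in $\R^d$. Proposition~\ref{constraint} and Theorem~\ref{primepower} give
$$q(k+2)-1\le (q-1)(d+2).$$
This means that $qk<(q-1)d$, so $d\ge D$.
\end{proof}

\section{Lower bounds for Tverberg numbers}

Theorem~\ref{complexes} is nearly sharp for skeleta of very large simplices. To go further we use the fact that the simplex in Proposition~\ref{constraint} has only $r(k+2)-1$ vertices.

\subsection{Distributions on the fibers}

\begin{prop}\label{measure}
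Let $K$ be a complex with at most $r(D+1)$ vertices, and let $g:K\to\R^D$ be as in Proposition~\ref{generic}. If $j>r$ is not divisible by $r$, then $T_j$ admits a splitting.
\end{prop}
\begin{proof}
Let $m=\lfloor j/r\rfloor+1$. Then $m>j/r$, and $m-1\le (j-1)/r$ because $r$ does not divide $j$.

We show first that for every $x\in T_j$ some vertex belongs to at least $m$ of the sets $\supp x_i$. Otherwise
$$\sum_{i=1}^j|\supp x_i|\le r(D+1)(m-1)\le (D+1)(j-1).$$
Subtracting $j$, we find that the left-hand side of~(\ref{count}) is at most $(j-1)D-1$, a contradiction.

For an $m$-element set $I\subset\{1,\dots,j\}$ put
$$a_I(x)=\sum_v\prod_{i\in I}x_i(v),$$
where $v$ runs over the vertices of $K$. Thus $a_I(x)>0$ exactly when the supports of the points $x_i$, $i\in I$, have a common vertex. We have shown that $\sum_Ia_I(x)>0$ on $T_j$. Therefore the formula
$$\mu_i(x)=\frac{\sum_{I\ni i}a_I(x)}{m\sum_Ia_I(x)}$$
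defines a probability measure on $\{1,\dots,j\}$ that depends continuously and equivariantly on $x\in T_j$.

It remains to check that this measure is never uniform. Let $Q$ be the set of indices of $r$ disjoint points in the tuple $x$. Every $I$ with $a_I(x)>0$ contains at most one element of $Q$. Hence
$$\sum_{i\in Q}\mu_i(x)\le\frac1m<\frac rj,$$
whereas the uniform measure of $Q$ equals $r/j$.
\end{proof}

\subsection{Almost $r$-embeddings of simplices}

\begin{prop}\label{parameters}
Let $r$ be not a prime power, $k\ge1$, and $s\ge r$. Then
$$N_r(d)\ge r(k+2)-1\qquad\text{for all}\quad d\ge k+\lfloor k/s\rfloor+2s-2r+4 .$$
\end{prop}
\begin{proof}
Let $K$ be the $k$-skeleton of $\Delta_{r(k+2)-2}$, let $D=k+\lfloor k/s\rfloor+1$, and let $g:K\to\R^D$ be given by Proposition~\ref{generic}. Since $(s+1)k<sD$, every fiber of $g$ has at most $s$ points.

Let $r\le j\le s$. If $r$ divides $j$, then $j$ is not a prime power, and all sets $T_j(\delta)$ admit splittings by Theorem~\ref{Ozaydin}. If $r$ does not divide $j$, then they admit splittings by Proposition~\ref{measure}, which applies because $K$ has $r(k+2)-1\le r(D+1)$ vertices.

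By Theorem~\ref{descent}, $K$ has an almost $r$-embedding in $\R^{D+2(s-r+1)}\subset\R^{d-1}$. We apply Proposition~\ref{constraint} to complete the proof.
\end{proof}

\begin{thm}\label{lower}
If $r$ is not a prime power, then $N_r(d)\ge r(d-3\sqrt d\,)$ for all $d$.
\end{thm}
\begin{proof}
If $d\le 9r^2$, then $r(d-3\sqrt d\,)\le (r-1)d$, and the claim follows from the bound $N_r(d)\ge(r-1)(d+1)$.

Let $d>9r^2$. Put $s=\lceil\sqrt d\,\rceil$ and $k=d-3s+2r-3$. Then $s\ge r$ and $1\le k<d\le s^2$. Hence $\lfloor k/s\rfloor\le s-1$ and
$$k+\lfloor k/s\rfloor+2s-2r+4\le k+3s-2r+3=d .$$
By Proposition~\ref{parameters},
$$N_r(d)\ge r(d-3s+2r-1)-1>r(d-3\sqrt d\,)+r(2r-4)-1,$$
and $r(2r-4)-1>0$ since $r\ge6$.
\end{proof}

\section{Upper bounds for Tverberg numbers}

\subsection{A Borsuk--Ulam type theorem}
In this subsection $r\ge2$ and $p=2r+1$ is prime. The group $\Z_p$ acts on $\R^p$ by cyclic shifts. A {\em window} is a subset of $\Z_p$ of the form $\{i+1,\dots,i+r\}$.

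Let $C$ be the graph on $\Z_p$ with edges $\{i,i+r\}$. It is a cycle of length $p$, and no two elements of a window are adjacent in $C$. Let $\Sigma$ be the simplicial complex whose faces are the subsets of $\Z_p$ that contain no window. The group $\Z_p$ acts freely on $C$ and on $\Sigma$.

\begin{prop}\label{sphere}
The complex $\Sigma$ is homeomorphic to $S^{2r-3}$.
\end{prop}
\begin{proof}
For an independent set of $r$ vertices of $C$, the gaps along $C$ are $2,\dots,2,3$. Two steps along $C$ add $2r\equiv-1 \pmod p$, so this set is a window. Thus the faces of $\Sigma$ are the sets with no $r$ independent vertices.

A proper subset of $\Z_p$ spans a disjoint union of paths in $C$. Therefore the size of its largest independent subset equals the least number of edges of $C$ needed to cover it. So the faces of $\Sigma$ are the sets that can be covered by $r-1$ edges of $C$. By Gale's evenness condition~\cite{Ga}, they form the boundary complex of the cyclic polytope of dimension $2r-2$ with $p$ vertices.
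\end{proof}

Recording the indices at which a vector is nearly maximal is a standard device in partial coincidence theorems; compare~\cite{CL}. We record local maxima instead, and this saves one dimension.

\begin{prop}\label{null}
Let $Z$ be a compact $\Z_p$-space and let $y:Z\to\R^p$ be an equivariant map such that no vector $y(z)$ is constant on a window. Then there is an equivariant map $\mu:Z\to\Sigma$ that is null-homotopic as a non-equivariant map.
\end{prop}
\begin{proof}
By compactness there is $\varepsilon>0$ such that for each $z$, every window contains indices $i,i+1$ with $|y_i(z)-y_{i+1}(z)|\ge\varepsilon$. Define functions on $Z$ by
$$m_i=\max\bigl\{0,\ \varepsilon+\min\{y_i-y_{i-1},\,y_i-y_{i+1}\}\bigr\}.$$
If $y_i\ge y_{i\pm1}$, then $m_i\ge\varepsilon$. In particular, $m=(m_i)$ is never zero. If $m_i>0$ and $m_{i+1}>0$, then $|y_i-y_{i+1}|<\varepsilon$, so the support of $m$ contains no window. Hence $\mu=m/\sum m_i$ is an equivariant map to $\Sigma$.

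Let $R_1=\{1,\dots,r-1\}$ and $R_2=\{r+1,\dots,2r-1\}$. Then $R_1\cup R_2$ is a face of $\Sigma$ of the top dimension $2r-3$.

Claim: {\em If $m_i(z)>0$ for all $i\in R_1$, then $m_i(z)\ge\varepsilon$ for some $i\in R_1$.}

Indeed, consecutive entries of $y(z)$ inside $R_1$ differ by less than $\varepsilon$. Considering the window $\{0\}\cup R_1$, we get $|y_0-y_1|\ge\varepsilon$. Since $m_1>0$, this implies $y_1>y_0$. In the same way the window $R_1\cup\{r\}$ gives $y_{r-1}>y_r$. So an index $i\in R_1$ at which $y$ attains its maximum over $R_1$ satisfies $y_i\ge y_{i\pm1}$, and the Claim follows.

Put $\theta=\max\{0,\ \varepsilon-\max_{i\in R_1}m_i\}$. Let $m_i'=\theta m_i$ for $i\in R_2$ and $m'_i=m_i$ for all other $i$. The vector $m'$ is never zero: either $m$ is nonzero somewhere on $R_1$, or $\theta=\varepsilon$ and $m'$ has the same support as $m$. The support of $m'$ is always contained in that of $m$. Hence $\mu'=m'/\sum m_i'$ is a map to $\Sigma$, and it is linearly homotopic to $\mu$.

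If $m'$ is positive on all of $R_1$, then $\theta=0$ by the Claim, and $m'$ vanishes on $R_2$. Thus $\mu'$ misses the interior of the face $R_1\cup R_2$. By Proposition~\ref{sphere} it is null-homotopic.
\end{proof}

\begin{thm}\label{upper}
If $r\ge2$ and $2r+1$ is prime, then $N_r(d)\le r(d+1)-2$ for all $d\ge1$.
\end{thm}
\begin{proof}
Let $N=r(d+1)-2$ and suppose that $f:\Delta_N\to\R^d$ is an almost $r$-embedding. Let $X$ be the join of $N+1$ copies of $C$, one for each vertex $v$ of $\Delta_N$. It is a sphere of dimension $2N+1$ with a free $\Z_p$-action. A point of $X$ is a nonnegative matrix $a=(a_{iv})$ with total sum $1$, each column of which is supported in an edge of $C$.

Put $\lambda_i=\sum_va_{iv}$. If $\lambda_i>0$, let $x_i\in\Delta_N$ be the point with $x_i(v)=a_{iv}/\lambda_i$. Two such points are disjoint if their indices are distinct and not adjacent in $C$. Define $F_i:X\to\R^{d+1}$ by
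$$F_i(a)=(\lambda_i,\lambda_if(x_i)),$$
with $F_i(a)=0$ for $\lambda_i=0$. These maps are continuous.

Let $W\subset\R^p$ be the subspace of vectors with zero sum and let $V=W^{d}$. Then $\dim V=2rd$, and $\Z_p$ acts freely on the unit sphere $S(V)$. The first $d$ coordinates of $(F_i)_{i\in\Z_p}$, projected to $W$, form an equivariant map $\varphi:X\to V$. The last coordinate forms an equivariant map $y:X\to\R^p$.

If $\varphi(a)=0$, then all $\lambda_i$ equal $1/p$ and the points $f(x_i)$ agree in their first $d-1$ coordinates. The points $x_i$ indexed by a window are disjoint, so $y(a)$ is not constant on any window. By compactness the same is true on $Z=\{a\mid |\varphi(a)|\le\gamma\}$ for some $\gamma>0$. Let $\mu:Z\to\Sigma$ be given by Proposition~\ref{null}. We define an equivariant map to the join,
$$\Psi:X\to S(V)\ast\Sigma,\qquad \Psi=t\,\frac{\varphi}{|\varphi|}+(1-t)\,\mu,\qquad t=\min\{1,|\varphi|/\gamma\}.$$
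A null-homotopy of $\mu$ deforms $\Psi$ into the cone $S(V)\ast\mathrm{pt}$. Hence $\Psi$ is null-homotopic.

We finish by Dold's argument~\cite{Do}. The join $S(V)\ast\Sigma$ is a free $\Z_p$-complex of dimension $2rd+2r-3=2N+1$, and $X$ is $2N$-connected. So there is an equivariant map $S(V)\ast\Sigma\to X$. Its composition with $\Psi$ is an equivariant null-homotopic self-map of $X$. The Lefschetz number of this map equals $1$. But the Lefschetz number of an equivariant self-map of a finite free $\Z_p$-complex is divisible by $p$, a contradiction.
\end{proof}

\subsection{Counterexamples to the conjectured formula and the growth rate}

\begin{cor}
The formula~{\rm(\ref{conj})} fails for every $d$ when $2r+1$ is prime. This happens for infinitely many $r$ that are not prime powers, starting with $r=6$.
\end{cor}
\begin{proof}
The first statement is Theorem~\ref{upper}. By Dirichlet's theorem there are infinitely many primes $p\equiv1\pmod{12}$, and for them $r=(p-1)/2$ is divisible by $6$.
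\end{proof}

\begin{cor}
Suppose that $r$ is not a prime power, and that $r+1$ is a prime power or $2r+1$ is a prime. Then
$$r(d-3\sqrt d\,)\le N_r(d)\le r(d+1),$$
and hence $N_r(d)/d\to r$ as $d\to\infty$. This covers every $r\le33$ that is not a prime power.
\end{cor}
\begin{proof}
The lower bound is Theorem~\ref{lower}. If $r+1$ is a prime power, then $N_r(d)\le N_{r+1}(d)=r(d+1)$ by Theorem~\ref{primepower}. This applies to $r=6$, $10$, $12$, $15$, $18$, $22$, $24$, $26$, $28$, $30$. If $2r+1$ is prime, we use Theorem~\ref{upper}. This applies to $r=14$, $20$, $21$, $33$.
\end{proof}

For $r=34$ our results give $34d-102\sqrt d\le N_{34}(d)\le N_{35}(d)\le 35d+33$.

\begin{question}
Is $N_{34}(d)\sim 34d$? Is the difference $6d-N_6(d)$ bounded?
\end{question}

\end{document}
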